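\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{amsfonts}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Per}{\operatorname{Per}}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Regular attracting Fatou components]{Classification of regular attracting Fatou components in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the biholomorphic types of the Fatou components of automorphisms of $\C^2$ whose orbits tend to a neutral fixed point at the power rate dictated by the leading terms of the map. They are exactly the products $\C\times R$, where $R$ is a disc, a punctured disc, an annulus, or a component of a level curve $\{P=1\}$ of a weighted homogeneous polynomial. In particular, attracting Fatou components in $\C^2$ can have continuous moduli, non-constant bounded holomorphic functions, and the homotopy type of a punctured surface of any genus.
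\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a holomorphic automorphism of $\C^d$, $d\ge 2$, fixing the origin $O$. Its \textit{Fatou components} are the connected components of the largest open set on which the iterates $F^n$ form a normal family, divergence to infinity being allowed. A Fatou component $\Omega$ is \textit{attracting} if $F(\Omega)=\Omega$ and $F^n\to O$ on $\Omega$. We ask which complex manifolds arise in this way, mainly for $d=2$.

If all eigenvalues of $dF_O$ have modulus less than $1$, then $\Omega\simeq\C^d$ \cite{RR}. For polynomial automorphisms of $\C^2$ the only possibility is again $\C^2$, by the work of Ueda \cite{U} and of Lyubich and Peters \cite{LP}.

When $dF_O$ is the identity, basins biholomorphic to $\C^2$ were found by Weickert \cite{W}, Hakim \cite{H} and Vivas \cite{V}. Open sets of orbits tending to $O$ are also known for dicritical germs, by Brochero Mart\'inez \cite{Br}, and for germs whose orbits spiral, by Astorg and Boc Thaler \cite{AB} and Boc Thaler \cite{Bo}. The continuous model for these phenomena is the real flow of a homogeneous vector field, studied by Abate and Tovena \cite{AT}.

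When the eigenvalues are neutral and resonant, basins were constructed by Bracci and Zaitsev \cite{BZ} in the one-resonant case and by Bracci and Rong \cite{BR} in the quasi-parabolic one-resonant case. Starting from \cite{BZ}, Bracci, Raissy and Stens{\o}nes \cite{BRS} obtained an attracting Fatou component biholomorphic to $\C\times\C^*$; see also Reppekus \cite{Re1}. To our knowledge, $\C^2$ and $\C\times \C^*$ are the only types of attracting Fatou components identified so far in dimension two. An account of the classification problem is given in \cite{Re2}.

The papers \cite{H, BZ, BR} give sufficient conditions for a basin to exist, and the orbits they find typically decay like powers of $n$. Here we go in the opposite direction. We start from such a rate, with no assumption on the direction of approach, on resonances or on small divisors, and we find all the possible components.

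We need some terminology. Fix real numbers $a_1,\ldots,a_d>0$ and let $E=\sum a_jx_j\,\partial/\partial x_j$. The \textit{weight} of a monomial $x^m$ is $\langle a,m\rangle$, and the weight of a term $x^m$ in the $j$-th component of a map is $\langle a,m\rangle-a_j$. We call $a$ \textit{admissible} if, after conjugation by an automorphism fixing $O$,
\begin{equation}\label{form}
F(x)=L\big(x+X(x)+H(x)\big),
\end{equation}
where $L$ is a diagonal unitary matrix, $X$ commutes with $L$ and has only terms of weight $1$, and $H$ has only terms of weight greater than $1$. We call a Fatou component $\Omega$ \textit{regular} if, for some admissible $a$, the sequences $n^{a_j}(F^n)_j$, $j=1,\ldots,d$, are locally uniformly bounded on $\Omega$.

For instance, if $F$ is tangent to the identity of order $k+1$, then $a_j=1/k$ is admissible. The condition then reads $\|F^n\|=O(n^{-1/k})$. This is the rate in the Leau--Fatou theorem, and the fastest possible one. Unequal weights are suggested by \cite{BR}, where different coordinates decay with different exponents.

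Our main results are the following.

\begin{theorem}\label{T:Main}
Let $\Omega$ be a regular Fatou component of an automorphism of $\C^2$. Then $\Omega$ is biholomorphic to $\C\times R$, where $R$ is either
\begin{enumerate}
\item the disc $\D$, the punctured disc $\D^*$, or an annulus $\{r<|\xi|<1\}$ with $0<r<1$; or
\item a connected component of the curve $\{P=1\}\subset\C^2$, where $P$ is a non-constant polynomial which is homogeneous for some positive weights.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:Real}
For every Riemann surface $R$ in this list there is an automorphism of $\C^2$, tangent to the identity at $O$, with a regular attracting Fatou component biholomorphic to $\C\times R$.
\end{theorem}

\begin{remark}
The two known types correspond to $P=z$ and $P=zw$, while $P=z^2+w^{2g+1}$ gives a once punctured surface of genus $g$. If $R$ is hyperbolic, Liouville's theorem shows that $\C\times R$ determines $R$. Hence the annuli give uncountably many pairwise non-biholomorphic attracting Fatou components in $\C^2$, all with non-constant bounded holomorphic functions. Runge embeddings of such products in $\C^2$, unrelated to dynamics, were constructed by Forstneri\v{c} and Wold \cite{FW}.
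\end{remark}

\begin{remark}
The proof also yields a necessary and sufficient condition for a basin with the given rate to exist (Remark \ref{R:crit}). It produces, moreover, quasi-parabolic one-resonant automorphisms of $\C^3$ with attracting Fatou components of arbitrary genus (Remark \ref{R:qp}). We do not classify the components which are not regular.
\end{remark}

The method is to view the rescaled orbits as approximate trajectories of the vector field $X+E$, in the spirit of the asymptotic pseudotrajectories of Bena\"im and Hirsch \cite{BH}. Section \ref{two} sets this up in any dimension. The two theorems are proved in Sections \ref{three} and \ref{four}.

\section{Regular Fatou components}\label{two}

Let $F$ be as in \eqref{form}. Choose $0<\delta<1/2$ such that all terms of $H$ have weight at least $1+2\delta$. For $n\ge1$ define the automorphisms
\[
y_n=\operatorname{diag}(n^{a_1},\ldots,n^{a_d})\,L^{-n}F^n,\qquad G_n=y_{n+1}\circ y_n^{-1}.
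\]
Regularity means that $(y_n)$ is locally bounded on $\Omega$. We regard $X$ as a polynomial vector field and put
\[
W=X+E,\qquad s_n=\log n .
\]
Let $\Phi_s$ and $\Theta_\sigma$ be the flows of $W$ and $X$. Orbits and invariant sets of $W$ refer to real time. Since $X$ commutes with $L$, substitution in \eqref{form} gives
\begin{equation}\label{euler}
G_n(y)=y+\frac{W(y)}{n}+O(n^{-1-2\delta})=\Phi_{s_{n+1}-s_n}(y)+O(n^{-1-2\delta}),
\end{equation}
uniformly on compact sets. By Cauchy's estimates the same holds for derivatives.

As $X$ has weight $1$, we have $[W,X]=[E,X]=X$. Therefore
\begin{equation}\label{affine}
d\Phi_s(X)=e^{-s}X,\qquad \Phi_s\circ\Theta_\sigma=\Theta_{e^{-s}\sigma}\circ\Phi_s .
\end{equation}
The second identity means that if $\gamma(s)$ is an integral curve of $W$, then so is $\Theta_{e^{-s}\sigma}(\gamma(s))$, as long as it is defined. Thus the flow of $W$ always contracts in the direction of $X$.

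We denote by $\Lambda(x)$ the set of limit points of the sequence $y_n(x)$. From $y_n(F(x))=\operatorname{diag}\big((\tfrac n{n+1})^{a_j}\big)Ly_{n+1}(x)$ we get
\begin{equation}\label{inv}
\Lambda(F(x))=L\Lambda(x).
\end{equation}

\begin{lemma}\label{L:limit}
Let $x\ne O$ and assume that $y_n(x)$ is bounded.
\begin{enumerate}
\item If $n_j\to\infty$ and $y_{n_j}(x)\to y$, then $\Phi_s(y)$ is defined for all $s\in\R$, and $y_{m_j}(x)\to\Phi_s(y)$ whenever $\log(m_j/n_j)\to s$. In particular $\Lambda(x)$ is a compact invariant set.
\item $O\notin\Lambda(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta(s)$ be the piecewise affine path with $\eta(s_n)=y_n(x)$. By \eqref{euler}, $\eta'(s)-W(\eta(s))\to0$ as $s\to\infty$. So the translates $\eta(s_{n_j}+\cdot)$ are bounded and equicontinuous, and each of their limits is the integral curve of $W$ through $y$. This proves (1).

The linear part of $X$ is strictly triangular when the variables are ordered by weight, so the eigenvalues of $dW_O$ are the $a_j$. Hence there are a Hermitian norm and $c,\rho>0$ with $\Re\langle W(y),y\rangle\ge2c\|y\|^2$ for $\|y\|\le\rho$. Since $G_n(O)=O$, the Schwarz lemma and \eqref{euler} give $\|G_n(y)\|\ge(1+c/n)\|y\|$ for $\|y\|\le\rho$ and $n$ large. Thus the non-zero sequence $y_n(x)$ leaves the ball of radius $\rho$ at arbitrarily large times. Its steps tend to zero, so it eventually stays outside the ball of radius $\rho/2$.
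\end{proof}

We now describe how basins are built. Write $\D_r=\{|\sigma|<r\}$. Let $R$ be a connected complex manifold of dimension $d-1$, with a Hermitian metric. A \textit{tube} over $R$ is a family of holomorphic maps $\gamma_s$ from open subsets of $R$ to $\C^d$, with the following property. For each relatively compact open set $R_0\subset R$ there are $s_*,r,C>0$ such that, for $s\ge s_*$:
\begin{itemize}
\item[(T1)] $\gamma_s$ is defined on $R_0$, and $s\mapsto\gamma_s(c)$ is an integral curve of $W$ for every $c\in R_0$;
\item[(T2)] the map $\chi_s(c,\sigma)=\Theta_\sigma(\gamma_s(c))$ is defined, injective and bounded by $C$ on $R_0\times\D_r$, and its Jacobian has modulus at least $s^{-C}$.
\end{itemize}
The \textit{basin} $B$ of the tube is the set of $x$ such that, for all large $n$,
\[
y_n(x)=\chi_{s_n}(c_n,\sigma_n),
\]
where $\sigma_n\to0$ and $c_n$ converges to a point $\pi(x)\in R$. By (T2), the point $\pi(x)$ is well defined, and so are $c_n,\sigma_n$ for large $n$.

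\begin{proposition}\label{P:tube}
The basin $B$ is a domain, and $\pi:B\to R$ is a holomorphic principal $(\C,+)$-bundle. In particular $B\simeq\C\times R$ if $R$ is Stein. Moreover:
\begin{enumerate}
\item $y_n=\gamma_{s_n}\circ\pi+O(n^{-\delta})$, locally uniformly on $B$;
\item for each compact $K\subset R$ there are $\rho,n_0$ such that $x\in B$ as soon as $y_n(x)\in\chi_{s_n}(K\times\D_\rho)$ for one $n\ge n_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take concentric coordinate balls $U\Subset U_1\Subset U_2\Subset U_3\Subset R_0$ around a given point of $R$, and take $\rho<r/3$. By (T2) and Cauchy's estimates, on $U_3\times\D_{2\rho}$ we have $\|(d\chi_s)^{-1}\|=O(s^C)$. Also, $\chi_s$ has an inverse with this Lipschitz bound on a ball of radius comparable to $s^{-2C}$ around each image point. Hence, by \eqref{euler} and \eqref{affine}, for large $n$ the map $g_n=\chi_{s_{n+1}}^{-1}\circ G_n\circ\chi_{s_n}$ is defined on $U_3\times \D_{2\rho}$ and satisfies
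\begin{equation}\label{gn}
g_n(c,\sigma)=\Big(c,\frac{n}{n+1}\,\sigma\Big)+O(n^{-1-\delta}).
\end{equation}

For large $n$, the second component preserves the discs $\D_\rho$ and $\D_{2\rho}$, because $\rho/(n+1)$ dominates the error. So an orbit which starts in $U_2\times\D_{2\rho}$ at a large time $n$ stays in $U_3\times\D_{2\rho}$. Its first coordinate $c_m$ converges to a limit $p_n(c,\sigma)$ which is holomorphic in the starting point, and summing \eqref{gn} gives
\[
|c_m-p_n(c,\sigma)|=O(m^{-\delta}),\qquad |\sigma_m|\le\frac nm|\sigma|+O(m^{-\delta}).
\]
This proves (1) and (2). It also shows that $B$ is open and $\pi$ is holomorphic.

Since $p_n(c,\sigma)=c+O(n^{-\delta})$, for large $n$ the map $c\mapsto p_n(c,\sigma)$ is injective on $U_1$ and its image contains $U$. We may therefore use $(p,\sigma)\in U\times\D_{2\rho}$, with $p=p_n(c,\sigma)$, as coordinates at time $n$. As $p_{n+1}\circ g_n=p_n$, the map $g_n$ becomes $(p,\sigma)\mapsto(p,f_n(p,\sigma))$, with $f_n=\frac n{n+1}\sigma+O(n^{-1-\delta})$. Cauchy's estimates give, for $\sigma,\sigma'\in\D_\rho$,
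\begin{equation}\label{diff}
(n+1)\big(f_n(p,\sigma)-f_n(p,\sigma')\big)=n(\sigma-\sigma')\big(1+O(n^{-1-\delta})\big).
\end{equation}

Let $\sigma^0_n(p)$ be the second coordinate of the orbit which starts from $(p,0)$ at a fixed large time. It tends to $0$ uniformly in $p$. By \eqref{diff}, the limit
\[
\zeta(x)=\lim_{n\to\infty}n\big(\sigma_n(x)-\sigma_n^0(\pi(x))\big)
\]
exists and is holomorphic on $\pi^{-1}(U)$. Again by \eqref{diff}, $\zeta$ is injective on each fiber of $\pi$.

Because $y_n$ is an automorphism, every point of $U\times\D_\rho$ in the coordinates at time $n$ comes from some $x\in B$. For this $x$ we have
\[
\zeta(x)=n(\sigma-\sigma_n^0(p))(1+O(n^{-\delta})).
\]
By Rouch\'e's theorem, $\zeta$ takes on each fiber all the values of modulus less than $n\rho/4$, for every large $n$. So $(\pi,\zeta):\pi^{-1}(U)\to U\times\C$ is a biholomorphism.

Finally, if $\pi(x)=\pi(x')$, then $\zeta(x)-\zeta(x')=\lim n(\sigma_n(x)-\sigma_n(x'))$, which does not depend on the choices made. Hence the transition maps are translations. If $R$ is Stein, then $H^1(R,\mathcal O)=0$ and the bundle is trivial.
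\end{proof}

Most of our tubes come from periodic orbits. For $\tau>0$, let $\Per_\tau$ be the set of $y$ such that $\Phi_s(y)$ is defined for $0\le s\le\tau$ and $\Phi_\tau(y)=y$. It is an analytic subset of the domain of $\Phi_\tau$, and it contains $O$ as an isolated point.

Let $y\in\Per_\tau\setminus\{O\}$. Then $X(y)\ne0$, since otherwise the orbit of $y$ would be an orbit of $E$, which is unbounded. Choose a linear form $\ell$ with $\ell(X(y))\ne0$. By \eqref{affine}, the derivative of $\ell(\Phi_\tau-\mathrm{id})$ at $y$ in the direction $X(y)$ is $(e^{-\tau}-1)\ell(X(y))\neq0$. So, near $y$, the set $\Per_\tau$ is contained in a smooth hypersurface transverse to $X$.

It follows that the points where $\Per_\tau$ has dimension $d-1$ form an open and closed subset of $\Per_\tau$, and that this subset is a manifold transverse to $X$. We call its connected components \textit{periodic hypersurfaces}, or \textit{periodic curves} if $d=2$. They are invariant, and they may consist entirely of zeros of $W$.

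\begin{proposition}\label{P:per}
Let $R$ be a periodic hypersurface. Then
\[
B(R)=\{x\in\C^d:\ \Lambda(x)\cap R\neq\emptyset\}
\]
is a regular Fatou component, and it is a principal $(\C,+)$-bundle over $R$. If $LR=R$, it is attracting.
\end{proposition}

\begin{proof}
Put $\gamma_s=\Phi_s|_R$. This family is periodic in $s$. The map $(c,\sigma)\mapsto\Theta_\sigma(c)$ is an embedding near every compact subset of $R\times\{0\}$, because $X$ is transverse to $R$. So $\gamma_s$ is a tube; let $B$ be its basin.

Clearly $B\subset B(R)$. Conversely, if $y\in\Lambda(x)\cap R$, apply Proposition \ref{P:tube}(2) with $K$ the union of the orbits through a compact neighborhood of $y$ in $R$. This gives $x\in B$. Thus $B=B(R)$, and by \eqref{inv} we have $F(B)=B$ when $LR=R$.

The sequence $(y_n)$ is locally bounded on $B$, so $B$ lies in a Fatou component $\Omega$. By normality and the identity principle, $F^n\to O$ locally uniformly on $\Omega$. It remains to prove that $\Omega=B$.

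Suppose not. Then there is a Euclidean ball contained in $B$ whose boundary contains a point $x_0\in\Omega\setminus B$. For large $n$ set $n'=\lfloor e^{-\tau}n\rfloor$ and
\[
v_n=\frac{\log\|y_n-y_{n'}\|}{\log n}.
\]
These functions are plurisubharmonic and locally uniformly bounded above on $\Omega$. Hence the upper semicontinuous regularization $v$ of $\limsup v_n$ is plurisubharmonic, or identically $-\infty$. Since $s_n-s_{n'}=\tau+O(1/n)$, Proposition \ref{P:tube}(1) gives $v\le-\delta$ on $B$.

The ball we chose has density $1/2$ at $x_0$. The sub-mean value inequality on small balls centered at $x_0$, together with upper semicontinuity, gives $v(x_0)\le\frac12(-\delta+v(x_0))$. That is, $v(x_0)\le-\delta$. By upper semicontinuity and Hartogs' lemma, there is a ball $V$ centered at $x_0$ on which
\begin{equation}\label{hartogs}
\|y_n-y_{n'}\|\le n^{-\delta/2}\quad\text{for all large }n.
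\end{equation}

Summing \eqref{hartogs} along the geometrically decreasing sequence $n,n',n'',\ldots$, we see that $(y_n)$ is uniformly bounded on $V$. Let $h$ be a locally uniform limit of a subsequence. By Lemma \ref{L:limit}(1) and \eqref{hartogs}, $h(V)\subset\Per_\tau$. This set is connected, and it meets $R$ because $V$ meets $B$. Hence $h(V)\subset R$. Therefore $x_0\in B(R)=B$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T:Main}}\label{three}

Let $d=2$ and let $D$ be any domain on which $(y_n)$ is locally bounded. We will show that $D$ is contained in a domain $B\simeq\C\times R$, with $R$ as in the statement, on which $(y_n)$ is also locally bounded. Such a $B$ lies in the Fatou set. So if $D=\Omega$ is a Fatou component, then $\Omega=B$, and the theorem follows.

Put $Q=\det(E,X)=\det(W,X)$. Fix $x\in D\setminus\{O\}$ and write $\Lambda=\Lambda(x)$.

\medskip
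\noindent\textit{Step 1: every point of $\Lambda\cap\{Q=0\}$ is a zero of $W$.}

Let $y$ be such a point. Since $y\ne O$, we can write $X(y)=-fE(y)$ with $f\in\C$. Because $X$ has weight $1$, the orbit of $y$ is $\exp(t(s)E)\,y$, where $t'=1-fe^t$ and $t(0)=0$. This gives
\[
e^{-t(s)}=f+(1-f)e^{-s}.
\]
If $f\ne1$, then in backward time the orbit either escapes to infinity or tends to $O$. Both are excluded by Lemma \ref{L:limit}. So $f=1$ and $W(y)=0$.

This settles the case $Q\equiv0$. Indeed, then $X=-PE$ for a polynomial $P$ of weight $1$, and $W=(1-P)E$. So $\Lambda$ meets a component $R$ of $\{P=1\}$, and $R$ is a periodic curve. Since $D$ is connected and lies in the Fatou set, Proposition \ref{P:per} gives $D\subset B(R)\simeq\C\times R$.

From now on we assume that $Q\not\equiv0$. Let $e\ne O$ be a zero of $W$. Choose local coordinates $(t,u)$ centered at $e$ with $E=\partial_t$. The relation $[E,X]=X$ gives $X=e^t(-p(u)\partial_t+q(u)\partial_u)$ for some holomorphic $p,q$. In the coordinates $Z=e^{-t}$ and $u$,
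\begin{equation}\label{local}
X=p(u)\,\partial_Z+\frac{q(u)}Z\,\partial_u,\qquad W=(p(u)-Z)\,\partial_Z+\frac{q(u)}Z\,\partial_u .
\end{equation}
Here $p(0)=1$, $q(0)=0$ and $q\not\equiv0$. Thus the zeros of $W$ are isolated, the curve $\{u=0\}$ lies in $\{Q=0\}$, and the eigenvalues of $dW_e$ are $-1$ and
\[
\mu=\mu(e):=q'(0).
\]

Since the zeros are isolated, $W$ induces a non-trivial circle action on every periodic curve $R$. A non-compact Riemann surface with such an action is $\C$, $\C^*$, $\D$, $\D^*$ or an annulus. All of these belong to our list. So, by Proposition \ref{P:per}, we are done if $\Lambda(x)$ meets a periodic curve for some $x\in D$. \textit{We assume from now on that this never happens.}

\medskip
\noindent\textit{Step 2: $\Lambda$ contains a zero of $W$.}

Suppose not. By Step 1, $W$ and $X$ are linearly independent on $\Lambda$. Let $y\in\Lambda$ be a recurrent point. There are $T>1$ and arbitrarily small $t_0,\sigma_0\in\C$ such that
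\[
\Phi_T(y)=\Theta_{\sigma_0}(\Phi_{t_0}(y)).
\]
Put $\tau=T-t_0$ and $\sigma=e^{t_0}\sigma_0/(1-e^{-\tau})$.

As $\Lambda$ is compact and invariant, there is $r>0$ such that $\Phi_s(y)$ is holomorphic and bounded on the half-strip $S=\{\Re s>-r,\ |\Im s|<r\}$. If $t_0$ and $\sigma_0$ are small enough, the same is true of
\[
\xi(s)=\Theta_{e^{-s}\sigma}(\Phi_s(y)),
\]
and $|\Im\tau|<r/2$. By \eqref{affine}, $\xi$ is an integral curve of $W$ and
\[
\xi(\tau)=\Theta_{e^{-\tau}\sigma+e^{t_0}\sigma_0}(y)=\Theta_\sigma(y)=\xi(0).
\]
Hence $\xi(s+\tau)=\xi(s)$ whenever $s$ and $s+\tau$ lie in $S$. Note also that $\xi(s)-\Phi_s(y)\to0$ as $s\to+\infty$.

If $\tau\notin\R$, the image of $S$ in the cylinder $\C/\tau\Z$ contains a neighborhood of one end, and the positive real axis tends to that end. There $\xi$ induces a bounded holomorphic map, which has a removable singularity. So $\xi(s)$ converges as $s\to+\infty$. The limit is a zero of $W$ in $\Lambda$, a contradiction.

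If $\tau\in\R$, then $\xi(S)\subset\Per_\tau$ and $\xi(0)\in\Lambda$. In particular $\xi$ is not constant. So $\Lambda$ meets a periodic curve, contrary to our assumption.

\medskip
\noindent\textit{Step 3: if $e\in\Lambda$ is a zero of $W$, then $y_n(x)\to e$.}

The number $\mu$ cannot be purely imaginary and non-zero. In that case $W$ would be linearizable at $e$ by Poincar\'e's theorem, and $e$ would lie on a periodic curve with $\tau=2\pi/|\mu|$.

Suppose $\Re\mu<0$. By \eqref{euler}, in a suitable norm there is $c>0$ with
\[
\|G_n(y)-e\|\le(1-c/n)\|y-e\|+O(n^{-1-2\delta})
\]
on a small ball around $e$. Hence every orbit which enters this ball at a large time stays there and converges to $e$, uniformly in the point of entry.

Now let $\Re\mu>0$ or $\mu=0$, and suppose that $y_n(x)\not\to e$. We use the last-entry argument of the Butler--McGehee lemma. Let $N$ be a small compact neighborhood of $e$ which contains no other zero of $W$ and does not contain $\Lambda$. Take $n_j\to\infty$ with $y_{n_j}(x)\to e$, and let $m_j$ be the last time before $n_j$ at which the sequence is outside $N$. Then $m_j\to\infty$, and we may assume that $y_{m_j}(x)\to y\in\Lambda\cap\partial N$.

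Since $\Phi_s(y)\ne e$ for all $s$, Lemma \ref{L:limit} gives $n_j/m_j\to\infty$. Therefore
\begin{equation}\label{entry}
\Phi_s(y)\in N\ \text{ for all } s\ge0,\qquad u(y)\ne0,
\end{equation}
where the second statement comes from Step 1. If $\Re\mu>0$, then $|u|$ grows exponentially along orbits in $N$, by \eqref{local}. This contradicts \eqref{entry}.

It remains to treat $\mu=0$. Write $q(u)=bu^{m+1}+\cdots$ with $b\ne0$ and $m\ge1$, and put
\[
U=-\frac1{mbu^m},\qquad \kappa=\frac{\delta}{m+1}.
\]
Then $W(U)=X(U)=q(u)/(bu^{m+1}Z)$. Take $N=\{|Z-1|\le\eta,\ |u|\le\epsilon\}$, choosing first $\eta$ and then $\epsilon$ so small that on $N$
\[
|p(u)-1|\le\frac\eta2,\qquad |W(U)-1|\le\frac1{10},\qquad \Big|\frac{bu^{m+1}p(u)}{q(u)}-1\Big|\le\frac1{10}.
\]
The set $\{\Re U>0\}$ is a union of $m$ disjoint sectors $\Sigma_1,\ldots,\Sigma_m$ of the $u$-plane. Let $A=1/(m|b|\epsilon^m)$ and
\[
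T_i=\{|Z-1|<\eta,\ u\in\Sigma_i,\ \Re U>A\}\subset N.
\]

Write $Z_n,u_n,U_n$ for the values of $Z,u,U$ along a sequence $y_n(x')$. If $y_n(x')\in N$, then \eqref{euler} gives
\begin{equation}\label{Zn}
Z_{n+1}-1=\Big(1-\frac1n\Big)(Z_n-1)+\frac{p(u_n)-1}n+O(n^{-1-2\delta}).
\end{equation}
If moreover $|u_n|\ge n^{-\kappa}$, it also gives
\begin{equation}\label{Un}
U_{n+1}=U_n+\frac{W(U)(y_n(x'))}n+O(n^{-1-\delta}).
\end{equation}
The condition $|u_n|\ge n^{-\kappa}$ says that $|U_n|\le n^{m\kappa}/(m|b|)$. For large $n$ it passes from $n$ to $n+1$, since \eqref{Un} changes $U_n$ only by $O(1/n)$.

It follows from \eqref{Zn} and \eqref{Un} that if
\begin{equation}\label{trap}
y_n(x')\in T_i\quad\text{and}\quad|u_n|>n^{-\kappa}
\end{equation}
for one large $n$, then the sequence stays in $T_i$ and $\Re U_n\to+\infty$. Consequently $x'$ belongs to
\[
B_i=\{x':\ y_n(x')\to e,\ \ U_n/\log n\to1,\ \ u_n\in\Sigma_i\text{ for large }n\}.
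\]
Conversely, the points of $B_i$ satisfy the open condition \eqref{trap} for all large $n$. So the $B_i$ are disjoint open sets.

Along the orbit in \eqref{entry} we have $\Re U\to+\infty$, and eventually $|Z-1|<\eta$. Thus $\Lambda$ meets some $T_i$, and $x$ satisfies \eqref{trap} for arbitrarily large $n$. Hence $y_n(x)\to e$, a contradiction. This completes Step 3.

\medskip
By Steps 2 and 3, $y_n$ converges at every point of $D\setminus\{O\}$ to a zero of $W$ different from $O$. The zeros are isolated, so Vitali's theorem gives a single zero $e\neq O$ such that
\begin{equation}\label{conv}
y_n\to e\quad\text{and}\quad dy_n\to0\quad\text{locally uniformly on }D.
\end{equation}
We examine the three possibilities for $\mu=\mu(e)$.

\medskip
\noindent\textit{Step 4: the case $\Re\mu>0$ does not occur.}

In a basis of eigenvectors of $dW_e$ we have, along the sequence $y_n(x)$,
\[
dG_n=\operatorname{diag}(1-1/n,\ 1+\mu/n)+o(1/n).
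\]
For large $n$ this matrix preserves the cone $\{|v_2|\ge|v_1|\}$, and it does not decrease $|v_2|$ there. Since $dy_n(x)$ is invertible, this contradicts \eqref{conv}.

\medskip
\noindent\textit{Step 5: the case $\Re\mu<0$.}

Let $B=\{x':y_n(x')\to e\}$. By Step 3 this set is open and the convergence is locally uniform on it. It contains $D$.

We use the following theorem of Peters \cite{P}. \textit{Let $f$ be an automorphism of $\C^d$ with an attracting fixed point at $O$. There is $\varepsilon>0$ with this property: if $f_1,f_2,\ldots$ are automorphisms fixing $O$ and $\|f_j-f\|<\varepsilon$ on the unit ball, then the set of points where $f_j\circ\cdots\circ f_1\to O$ is biholomorphic to $\C^d$.}

By \eqref{euler}, the automorphisms $h_j=y_{2^{j+1}}\circ y_{2^j}^{-1}$ converge to $\Phi_{\log2}$ uniformly near $e$. Let $e_j=y_{2^j}(x)$, which tends to $e$, and put
\[
f_j(\xi)=\rho^{-1}\big(h_j(e_j+\rho\xi)-e_{j+1}\big).
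\]
These automorphisms fix $O$. If $\rho$ is small and $j\ge j_0$, they are $\varepsilon$-close on the unit ball to the linear map $f=d(\Phi_{\log2})_e$, whose eigenvalues have modulus less than $1$. The basin of the sequence $(f_j)_{j\ge j_0}$ is an affine image of $y_{2^{j_0}}(B)$. Hence $B\simeq\C^2$.

\medskip
\noindent\textit{Step 6: the case $\mu=0$.}

We first show that $D$ lies in one of the sets $B_i$. Let $x'\in D$. If $|u_n|\ge n^{-\kappa}$ for arbitrarily large $n$, then \eqref{Un} holds from some time on, and $x'\in\bigcup B_i$.

Otherwise $u_n=O(n^{-\kappa})$, and \eqref{Zn} gives $Z_n-1=O(n^{-\kappa})$. In a basis of eigenvectors we then have
\[
dG_n=\operatorname{diag}(1-1/n,\ 1)+O(n^{-1-\kappa})
\]
along the sequence. The diagonal matrices and their products have norm $1$, and the errors are summable. So the products $dG_n\cdots dG_{n_0}$ have norm at least $1/2$ when $n_0$ is large. This contradicts \eqref{conv}. Thus $D\subset\bigcup B_i$, and $D$ lies in one $B_i$ by connectedness.

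We now show that $B_i$ is the basin of a tube over $\C$. Fix $y_*\in T_i$. Let $g$ be a primitive of $p/q$ on $\Sigma_i\cap\{\Re U>A\}$, and let $\psi=g(u)-\log Z$, normalized by $\psi(y_*)=0$. By \eqref{local},
\[
W(\psi)=1,\qquad X(\psi)=0.
\]
Also $dg/dU=bu^{m+1}p/q$ has positive real part on the half-plane $\{\Re U>A\}$, so $g$ is injective.

Consider the flow of $e^{i\theta}W$ with $|\theta|<\pi/4$. In $T_i$ it increases $\Re U$, and near $|Z-1|=\eta$ it decreases $|Z-1|$. So $\xi(t)=\Phi_t(y_*)$ is holomorphic on the sector $|\arg t|<\pi/4$, with values in $T_i$. It satisfies $\psi(\xi(t))=t$ and $|U(\xi(t))-U(y_*)-t|\le|t|/10$, and it tends to $e$ as $t\to\infty$.

Put $\gamma_s(c)=\xi(s+c)$. Condition (T1) is clear. For $c$ bounded, $s$ large and $|\sigma|$ small, the point $\chi_s(c,\sigma)$ lies in $T_i$ and $\psi(\chi_s(c,\sigma))=s+c$. Since $X(e)\ne0$, it follows that $\chi_s$ is injective. Its Jacobian is comparable to $|Q(\xi(s+c))|$, hence to $s^{-1-1/m}$. So (T2) holds as well.

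The basin of this tube is clearly contained in $B_i$. Conversely, let $x'\in B_i$. Near $y_n(x')$ we have $\|d\psi\|=O(|u_n|^{-m-1})=O(\log^2n)$. So, by \eqref{euler}, the sequence $c_n=\psi(y_n(x'))-s_n$ has summable increments and converges.

The points $y_n(x')$ and $\xi(s_n+c_n)$ both tend to $e$, and $X(Z)=1$ at $e$. Hence there are $\sigma_n\to0$ such that $y_n(x')$ and $\chi_{s_n}(c_n,\sigma_n)$ have the same coordinate $Z$. They also give the same value to $\psi$, so they coincide, by the injectivity of $g$.

Thus $B_i$ is the basin of the tube. By Proposition \ref{P:tube}, $B_i\simeq\C^2$ and $(y_n)$ is locally bounded on it. This completes the proof of Theorem \ref{T:Main}.

\begin{remark}\label{R:crit}
The constructions of the sets $B(R)$, $B$ and $B_i$ do not depend on the existence of $D$. We have therefore obtained the following criterion for $d=2$. \textit{The sequence $(y_n)$ is bounded on some non-empty open set if and only if $W$ has a periodic curve, or a zero $e\ne O$ with $\Re\mu(e)<0$ or $\mu(e)=0$.} For maps tangent to the identity and equal weights, the last two cases are the basins of Hakim \cite{H} and those found by Vivas \cite{V} along irregular directions.
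\end{remark}

\section{Proof of Theorem \ref{T:Real}}\label{four}

By a theorem of Forstneri\v{c} \cite{F} (see also \cite{W}), every finite jet at $O$ of a local biholomorphism of $(\C^d,O)$, $d\ge2$, is the jet of an automorphism of $\C^d$. Terms of large degree have weight greater than $1$. So, given $L$ and $X$ as in \eqref{form}, there is an automorphism $F$ of that form.

We take $d=2$ and $L=\mathrm{id}$. By Proposition \ref{P:per}, and since open Riemann surfaces are Stein, it is enough to find a field $X$ of weight $1$, without linear part, such that $W=X+E$ has a periodic curve biholomorphic to $R$.

If $R$ is a component of $\{P=1\}$, normalize the weights so that $P$ has weight $1$, and take $X=-PE$. Then $W=(1-P)E$ vanishes on $R$. As $R$ is closed and connected, it is a periodic curve.

For the remaining surfaces take $a_1=a_2=1/2$, fix $0\le r<1$, and let
\[
X=-zw\,E+q(z,w)\Big(z\frac{\partial}{\partial z}-w\frac{\partial}{\partial w}\Big),\qquad
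q(z,w)=\frac{i\,(z-r^2w)(z-w)}{2(r^2-1)}.
\]
Then $W(zw)=zw(1-zw)$, so the hyperbola $Y=\{zw=1\}$ is invariant. On $Y$, the function $t=z^2$ satisfies
\[
W(t)=\frac{i\,(t-r^2)(t-1)}{r^2-1}.
\]
Therefore $h=(t-r^2)/(t-1)$ satisfies $W(h)=ih$. The map $h$ is an unramified double covering of $\mathbb P^1\setminus\{r^2,1\}$ by $Y$, the omitted values corresponding to $t=0$ and $t=\infty$. The flow of $W$ is the lift of the rotation $h\mapsto e^{is}h$.

It follows that every point of $Y$ with $|h|\notin\{r^2,1\}$ belongs to $\Per_{4\pi}$. The other points of $Y$ escape to infinity before time $2\pi$. Hence the connected components of $Y\cap\{|h|\ne r^2,1\}$ are open and closed in $\Per_{4\pi}$. That is, they are periodic curves.

Over the disc $\{1<|h|\le\infty\}$ the covering is trivial, and we obtain two periodic curves biholomorphic to $\D$. Along a circle $|h|=\rho$ with $r^2<\rho<1$, the function $t=(h-r^2)/(h-1)$ winds once around $0$. So over $\{r^2<|h|<1\}$ the covering is connected, and we obtain a periodic curve biholomorphic to $\{r<|\xi|<1\}$. This is $\D^*$ for $r=0$, and an arbitrary annulus for $0<r<1$. Theorem \ref{T:Real} is proved.

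\begin{remark}\label{R:qp}
Proposition \ref{P:per} also applies to the eigenvalues considered in \cite{BR}. Let $|\lambda|=1$, with $\lambda$ not a root of unity, and let $L=\operatorname{diag}(1,\lambda,\lambda^{-1})$ act on $(z,w_1,w_2)\in\C^3$. For $g\ge1$ put
\[
u=w_1w_2,\qquad P=uz^2+u^{2g}.
\]
This polynomial is $L$-invariant, and it has weight $1$ for the weights $\big(\frac{2g-1}{4g},\frac1{4g},\frac1{4g}\big)$. With $X=-PE$, the set $\{P=1\}$ is an $L$-invariant periodic hypersurface. It is biholomorphic to $\C^*\times\Sigma_g$, where $\Sigma_g=\{(z,u):uz^2+u^{2g}=1\}$ is an affine curve of genus $g$. Hence, for every such $\lambda$ and $g$, there is a quasi-parabolic one-resonant automorphism of $\C^3$ with an attracting Fatou component biholomorphic to $\C\times\C^*\times\Sigma_g$.
\end{remark}

\end{document}
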